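\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\def\EE{\mathbb{E}}
\def\RR{\mathbb{R}}
\def\wh{\widehat}
\def\wt{\widetilde}
\def\Y{\mathcal{Y}}
\def\T{\mathcal{T}}
\def\M{\mathcal{M}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Exact constants in adaptive estimation of high-dimensional\\ matrices of reduced rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider multivariate response regression with Gaussian errors, $n$ responses and an arbitrary design of rank $q$. Bunea, She and Wegkamp (2011) showed that rank selection attains, up to multiplicative constants, the best balance between the error of a rank $k$ approximation and the number $k(n+q-k)$ of free parameters. We construct an estimator for which both constants equal one. In units of the noise variance, and with $N=n+q$, the remainder is at most a numerical multiple of the smaller of $(k+1)(N\log N)^{2/3}$ and $N\log^3N$. The bound is valid in all dimensions and for all coefficient matrices.

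The estimator is given in closed form after one singular value decomposition. Without knowledge of the rank, it attains the minimax risk over matrices of rank $r$ up to a factor that tends to one as $N\to\infty$, uniformly in $r\ge1$ and in the design. In particular, we confirm a conjecture of Donoho and Gavish (2014) on the minimaxity gap of nuclear norm penalization. A second estimator, obtained from a convex program, has small explicit constants and allows for unknown variance.
\end{abstract}

\section{Introduction}

This paper is concerned with prediction in the model
\begin{equation}\label{mod}
Y=XA+E .
\end{equation}
Here $Y$ is an $m\times n$ matrix of responses, $X$ is a fixed $m\times p$ design of rank $q\ge1$, the $p\times n$ matrix $A$ is unknown, and the entries of $E$ are independent $N(0,\sigma^2)$. We write $d_1(B)\ge d_2(B)\ge\cdots$ for the singular values of a matrix $B$ and $r(B)$ for its rank, and we set
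\[
N=n+q,\qquad \ell=n\wedge q,\qquad D_k=k(N-k),\quad 0\le k\le \ell .
\]
Thus $D_k$ is the dimension of the set of mean matrices $XB$ of rank $k$.

Least squares estimation under a rank constraint goes back to Anderson (1951) and Izenman (1975). Bunea, She and Wegkamp (2011) chose the rank by a penalized criterion, the Rank Selection Criterion (RSC). Their main result, Theorem 7 and Corollary 8 of that paper, bounds the squared prediction error of the RSC estimator by
\begin{equation}\label{bsw}
\min_{k\ge1}\Big\{c_1\sum_{j>k}d_j^2(XA)+c_2\,\sigma^2k(\sqrt n+\sqrt q)^2\Big\},
\end{equation}
with high probability and, up to an exponentially small term, in expectation. The constants satisfy $c_1>1$ and $c_2>6+4\sqrt2$, and $c_2\to\infty$ as $c_1\to1$. Giraud (2011) refined the penalty and treated unknown variance for general designs; see also Klopp (2011) and Bing and Wegkamp (2019). The value $c_1=1$ can be reached by nuclear norm penalization, as in Koltchinskii, Lounici and Tsybakov (2011), or by exponential weighting, as in Dalalyan (2020). The stochastic term in these bounds exceeds $\sigma^2D_k$ by a constant or logarithmic factor.

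Exact constants are known in more restricted settings, for the design $X=I$. When the rank stays fixed and $n$ and $q$ grow proportionally, the asymptotically best shrinkage of singular values was found by Shabalin and Nobel (2013) and Gavish and Donoho (2014, 2017). For $n=q$ and rank $r$, its worst asymptotic loss is $2nr\sigma^2$, against $3nr\sigma^2$ for the best hard threshold. As RSC is a hard threshold, no choice of its tuning parameter gives the optimal constant. For elongated matrices, the oracle inequality of Matsuda (2022) for the estimator of Efron and Morris (1972) gives both constants equal to one with a remainder of order $\sigma^2\ell^2$, which is negligible only if $\ell^2\ll kN$.

For rank proportional to the dimensions, Donoho and Gavish (2014) determined the minimax risk within a factor of at most three, and asked whether nuclear norm penalization can be improved by that factor. In the same regime, Troiani et al.\ (2022) derived the limiting Bayes risk for a rotationally invariant prior with a given limiting spectrum. Recently He et al.\ (2026, Lemma 1) showed that this risk, divided by the noise variance, is largest in the low noise limit. They evaluate that limit as the normalized number of parameters when the signal is a product of Gaussian matrices. This is the closest Bayesian counterpart of our work. It concerns a fixed limiting spectrum, and it provides neither a finite sample bound nor uniformity in the signal.

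Our aim is one estimator and one finite sample inequality that give the exact constants in all these regimes, and in those between them. We construct $\wh A$ such that, for every $X$ and $A$,
\begin{equation}\label{main}
\EE\|X\wh A-XA\|_F^2\le\min_{0\le k\le\ell}\Big\{\sum_{j>k}d_j^2(XA)+\sigma^2k(n+q-k)+c\,\sigma^2\Delta_k\Big\},
\end{equation}
where $c$ is a numerical constant and
\[
\Delta_k=\min\big\{(k+1)(N\log N)^{2/3},\ N\log^3N\big\}.
\]
Since $D_k\ge kN/2$, the ratio $\Delta_k/D_k$ tends to zero uniformly in $k\ge1$. Moreover, however large $k$ is, the remainder never exceeds the cost $N$ of one more unit of rank by more than a multiple of $\log^3N$. The term $\sigma^2D_k$ cannot be lowered.

The proof uses no limit theorem for random matrices. We show that the unbiased risk estimate of $\wh A$ lies below the smallest value of Mallows' criterion, up to the remainder, for almost every data set. Section 2.1 defines the estimator. In Section 2.2 we find, for each $k$, a correction of the rank $k$ least squares estimator whose unbiased risk estimate is at most Mallows' criterion plus a single term. That term is small if the $k$ largest singular values are well separated from the others. In Section 2.3 we show that such a separation holds automatically when $k$ minimizes the criterion, because the penalty is concave. Section 2.4 proves (\ref{main}) and its minimax consequences. Section 2.5 treats a second estimator and unknown $\sigma^2$. Section 3 compares our results with those for nuclear norm penalization, and two standard arguments are given in Appendices A and B.

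\section{Rank selection with shrinkage}

\subsection{Methodology}

Let the columns of the $m\times q$ matrix $\Gamma$ be an orthonormal basis of the column space of $X$, let $P=\Gamma\Gamma'$, and set
\[
Z=\Gamma'Y/\sigma,\qquad \Theta=\Gamma'XA/\sigma .
\]
The $q\times n$ matrix $Z-\Theta$ has independent $N(0,1)$ entries, and $\sigma d_j(\Theta)=d_j(XA)$. Let $Z=\sum_{j\le\ell}y_ju_jv_j'$ be the singular value decomposition. With probability one, $y$ belongs to
\[
\Y=\{y\in\RR^\ell:\ y_1>\cdots>y_\ell>0\}.
\]
With $X^-$ the Moore-Penrose inverse, each map $\eta:\Y\to\RR^\ell$ defines an estimator
\[
A(\eta)=\sigma X^-\Gamma\sum_{j\le\ell}\eta_j(y)u_jv_j',
\qquad
\|XA(\eta)-XA\|_F^2=\sigma^2\Big\|\sum_j\eta_ju_jv_j'-\Theta\Big\|_F^2 .
\]
For instance, $\eta=(y_1,\ldots,y_k,0,\ldots,0)$ gives the least squares estimator of rank $k$. The criterion of Mallows (1973) for this estimator, with $D_k$ as its number of parameters, is
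\[
C_k=T_k+2D_k-nq,\qquad T_k=\sum_{i>k}y_i^2 .
\]

Put $a=|n-q|$ and $\alpha=(a-1)_+$. For $0\le k\le\ell$, we replace truncation at $k$ by the map $\eta^k$ with coordinates
\begin{equation}\label{etak}
\eta^k_j=y_j-\frac{\alpha}{y_j}-\sum_{i>k}\frac{2y_j}{y_j^2-y_i^2}\quad(j\le k),
\qquad
\eta^k_i=\sum_{j\le k}\frac{2y_i}{y_j^2-y_i^2}\quad(i>k).
\end{equation}
Thus $\eta^0=0$, and $\eta^\ell$ is the Efron-Morris rule when $a\ge2$. We measure how close the two groups of singular values are by
\[
W_k=\sum_{j\le k<i}\omega_{ij},\qquad
\omega_{ij}=\frac{2}{(y_j-y_i)^2}+\frac{2}{(y_j+y_i)^2}=\frac{4(y_j^2+y_i^2)}{(y_j^2-y_i^2)^2}.
\]

Our tuning parameters depend on $N$ only. They are
\[
\gamma=2\log_2(N+1),\qquad \Lambda=4+16\gamma^2,\qquad \kappa=c_0(N\log N)^{2/3},
\]
\[
\mu_*=2(N+\kappa),\qquad K=\lceil 2\Lambda\mu_*\kappa^{-1}\log N\rceil,
\]
where $c_0\ge1$ is a numerical constant such that
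\begin{equation}\label{tune}
32\Lambda\mu_*(K^2+N)\le\kappa^3\qquad\text{for all }N\ge2 .
\end{equation}
Such a constant exists. Indeed, let $\lesssim$ denote inequality up to a numerical factor. Uniformly in $c_0\ge1$ we have $\Lambda\lesssim\log^2N$, $\mu_*\lesssim c_0N$ and $K\lesssim\log^3N+N^{1/3}\log^{7/3}N\lesssim\sqrt N$. The left side of (\ref{tune}) is therefore $\lesssim c_0N^2\log^2N$, while the right side equals $c_0^3N^2\log^2N$. Once $c_0$ is fixed, we also have $\kappa K\lesssim N\log^3N$. Define the additional penalty
\[
R_k=\sum_{j=1}^k\pi_j,\qquad \pi_j=\kappa(2-j/K)_+ .
\]
It is concave in $k$, and
\begin{equation}\label{Rk}
\kappa(k\wedge K)\le R_k\le2\kappa(k\wedge K),\qquad R_k+3\kappa\lesssim\Delta_k .
\end{equation}

The estimator is computed as follows.
\begin{enumerate}
\item Compute $H_k=C_k+R_k$ for $0\le k\le\ell$, and $H_*=\min_kH_k$.
\item Compute the scores $\phi_k=(f_k\wedge g_k)_+$, where
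\[
f_k=2\Big(\frac{R_k}{\Lambda W_k}\Big)^{1/2}-1,\qquad g_k=1-\frac{H_k-H_*}{\kappa}.
\]
For $k=0$ and $k=\ell$, where $W_k=0$, set $f_k=+\infty$.
\item Form $w_k=\phi_k^\gamma/\sum_l\phi_l^\gamma$ and $\wh\eta=\sum_kw_k\eta^k$. The final estimator is $\wh A=A(\wh\eta)$.
\end{enumerate}
A rank receives positive weight if it nearly minimizes the criterion and splits the singular values into separated groups. Proposition \ref{sep} below shows that $\max_k\phi_k=1$, so the weights are well defined. With cumulative sums, $\wh\eta$ is obtained from $y$ in $O(\ell^2)$ operations.

\subsection{Unbiased risk estimation for a given rank}

We write $|\cdot|$ for the Euclidean norm in $\RR^\ell$. Let
\[
J(y)=\prod_iy_i^a\prod_{j<i}(y_j^2-y_i^2),\qquad \xi=\nabla\log J,
\]
and, for a locally Lipschitz map $\eta$, define almost everywhere
\begin{equation}\label{U}
U(\eta)=|y-\eta|^2-nq+2\eta\cdot\xi+2\dv\eta .
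\end{equation}
We call such a map \emph{regular} if, for some finite $L$,
\[
|\eta|\le L(1+|y|+\alpha/y_\ell),\qquad \max_i|\partial_i\eta_i|\le L(1+|y|+\alpha/y_\ell^2)\quad\text{a.e.},
\]
and if, in case $a=0$, also $|\eta_\ell|\le Ly_\ell$. The following formula is due to Stein (1974); see also Cand\`es, Sing-Long and Trzasko (2013). Appendix A proves it under our conditions.

\begin{lemma}\label{stein}
If $\eta$ is regular, then $\EE\|XA(\eta)-XA\|_F^2=\sigma^2\,\EE\,U(\eta)$.
\end{lemma}

The next lemma explains why Mallows' criterion is the right target for $U$. For a signal of rank $k$, bounds of this kind are classical in tests of dimensionality, see Schott (1984).

\begin{lemma}\label{mallows}
For $0\le k\le\ell$, we have $\EE\,T_k\le\sum_{j>k}d_j^2(\Theta)+nq-D_k$. Equivalently,
\[
\EE\,C_k\le\sum_{j>k}d_j^2(\Theta)+D_k .
\]
\end{lemma}
\begin{proof}
Let $[V_1,V_2]$ be an orthogonal $n\times n$ matrix in which $V_1$ consists of $k$ leading right singular vectors of $\Theta$. Let $\Pi$ be the projection onto the column space of $ZV_1$. It has rank $k$ almost surely and is independent of $ZV_2$. Since $r(\Pi Z)\le k$, the Eckart-Young theorem gives
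\[
T_k\le\|Z-\Pi Z\|_F^2=\|(I-\Pi)ZV_2\|_F^2 .
\]
Given $\Pi$, the right side has mean $\|(I-\Pi)\Theta V_2\|_F^2+(q-k)(n-k)$. It remains to note that $\|\Theta V_2\|_F^2=\sum_{j>k}d_j^2(\Theta)$ and $(q-k)(n-k)=nq-D_k$.
\end{proof}

We also need an algebraic identity that is familiar from the theory of Calogero systems, see Calogero (1971) and Olshanetsky and Perelomov (1983). For $I\subseteq\{1,\ldots,\ell\}$ and $b\ge0$, let $\xi^{I,b}\in\RR^\ell$ vanish outside $I$ and have coordinates
\[
\xi^{I,b}_i=\frac b{y_i}+\sum_{j\in I\setminus\{i\}}\frac{2y_i}{y_i^2-y_j^2},\qquad i\in I .
\]
In particular, $\xi=\xi^{\{1,\ldots,\ell\},a}$.

\begin{lemma}\label{calogero}
We have
\[
y\cdot\xi^{I,b}=|I|(|I|-1+b),\qquad
|\xi^{I,b}|^2=b^2\sum_{i\in I}y_i^{-2}+\sum_{i,j\in I,\ j<i}\omega_{ij}.
\]
\end{lemma}
\begin{proof}
Put $\lambda_i=y_i^2$. In the first expression each pair contributes $2\lambda_i/(\lambda_i-\lambda_j)+2\lambda_j/(\lambda_j-\lambda_i)=2$. For the second, expand the squares. The terms linear in $b$ add up to $4b\sum_{i\ne j}(\lambda_i-\lambda_j)^{-1}=0$. The terms with three distinct indices cancel, since
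\[
\frac{\lambda_i}{(\lambda_i-\lambda_j)(\lambda_i-\lambda_l)}
+\frac{\lambda_j}{(\lambda_j-\lambda_i)(\lambda_j-\lambda_l)}
+\frac{\lambda_l}{(\lambda_l-\lambda_i)(\lambda_l-\lambda_j)}=0 .
\]
Each pair contributes $4(\lambda_i+\lambda_j)/(\lambda_i-\lambda_j)^2=\omega_{ij}$.
\end{proof}

For a given $k$, we write $\xi^-=\xi^{\{k+1,\ldots,\ell\},a}$. By Lemma \ref{calogero}, $y\cdot\xi^-=e_k$ and $y\cdot\xi=e_0$, where
\begin{equation}\label{ek}
e_k=(\ell-k)(\ell-k-1+a),\qquad 0\le e_k\le nq,\qquad e_0-e_k=D_k-k .
\end{equation}

\begin{prop}\label{eachk}
For $0\le k\le\ell$ and every $y\in\Y$,
\[
U(\eta^k)=C_k+W_k-\alpha^2\sum_{j\le k}y_j^{-2}.
\]
\end{prop}
\begin{proof}
Set $S=\sum_{j\le k}y_j^{-2}$, $\xi^+=\xi^{\{1,\ldots,k\},a-\alpha}$ and $y^-=(0,\ldots,0,y_{k+1},\ldots,y_\ell)$. Completing the square in (\ref{U}) gives
\[
U(\eta)=|y-\eta-\xi|^2-|\xi|^2+2e_0-nq+2\dv\eta .
\]
By (\ref{etak}), $y-\eta^k-\xi=(y^--\xi^-)-\xi^+$. The two terms have disjoint supports, so
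\[
|y-\eta^k-\xi|^2=T_k-2e_k+|\xi^-|^2+|\xi^+|^2 .
\]
Lemma \ref{calogero} yields
\[
|\xi|^2-|\xi^-|^2-|\xi^+|^2=W_k+(2a\alpha-\alpha^2)S,
\]
and differentiation of (\ref{etak}) yields $\dv\eta^k=k+\alpha S+W_k$. Hence
\[
U(\eta^k)=T_k+2(e_0-e_k+k)-nq+W_k+\alpha(2-2a+\alpha)S .
\]
Now use (\ref{ek}) and the fact that either $\alpha=0$ or $a=\alpha+1$.
\end{proof}

\noindent{\sc Remark.} For $0<k<\ell$, the map $\eta^k$ is not regular, as it is unbounded near $y_k=y_{k+1}$. We use Proposition \ref{eachk} only as a pointwise identity, on sets where $W_k$ is bounded.

\subsection{Separation at the selected rank}

The following result is deterministic. It states that a strictly concave penalty can only cut the singular values at a place where they are spread out.

\begin{prop}\label{sep}
If $H_k=H_*$, then $\Lambda W_k\le R_k$. Consequently $\max_k\phi_k=1$ on $\Y$.
\end{prop}
\begin{proof}
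We may assume that $0<k<\ell$. The penalty $2D_j+R_j$ has increments
\[
\mu_j=2(N-2j+1)+\pi_j,\qquad 1\le j\le\ell,
\]
which decrease in $j$ and lie in $(0,\mu_*]$. Fix $j\le k<i$. Let $\mu^+$ be the average of $\mu_j,\ldots,\mu_k$ and let $\mu^-$ be the average of $\mu_{k+1},\ldots,\mu_i$. Define $\pi^+$ and $\pi^-$ in the same way. The inequalities $H_k\le H_{j-1}$ and $H_k\le H_i$ read
\[
\sum_{l=j}^k(y_l^2-\mu_l)\ge0,\qquad \sum_{l=k+1}^i(y_l^2-\mu_l)\le0 .
\]
As the $y_l$ decrease, we obtain $y_j^2\ge\mu^+>\mu^-\ge y_i^2$. On $u>v\ge0$, the function $(u+v)/(u-v)^2$ decreases in $u$ and increases in $v$. Therefore
\begin{equation}\label{omega}
\omega_{ij}\le\frac{8\mu_*}{(\mu^+-\mu^-)^2},\qquad
\mu^+-\mu^-=2(i-j+1)+(\pi^+-\pi^-),\qquad \pi^+\ge\pi^- .
\end{equation}

Suppose first that $k>K$. At most $h$ of the pairs $j\le k<i$ have $i-j=h$, so
\[
W_k\le2\mu_*\sum_{h=1}^{\ell-1}\frac{h}{(h+1)^2}\le2\mu_*\log N\le\frac{\kappa K}{\Lambda}\le\frac{R_k}{\Lambda},
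\]
by the definition of $K$ and (\ref{Rk}).

Suppose next that $k\le K$. The sequence $\pi_l$ is linear for $l\le2K$. If $i\le2K$, this gives $\pi^+-\pi^-=\kappa(i-j+1)/(2K)$. If $i>2K$, then $\pi^-$ is at most its value for $i=2K$, and $\pi^+-\pi^-\ge\kappa(2K-j+1)/(2K)\ge\kappa/2$. In both cases (\ref{omega}) implies
\[
\omega_{ij}\le\frac{32\mu_*}{\kappa^2}\Big\{\frac{K^2}{(i-j+1)^2}+1\Big\}.
\]
We sum over $i$, using $\sum_{h\ge2}h^{-2}<1$, and then over $j$. By (\ref{tune}) and (\ref{Rk}),
\[
W_k\le\frac{32\mu_*k(K^2+N)}{\kappa^2}\le\frac{\kappa k}{\Lambda}\le\frac{R_k}{\Lambda}.
\]
Thus $f_k\ge1=g_k$ at a minimizer $k$. Since $g_l\le1$ for all $l$, the last claim follows.
\end{proof}

\subsection{Error bounds for the estimator}

We first evaluate the cost of using data dependent weights. The calculation follows the treatment of mixtures in Leung and Barron (2006). It is also a version of the IMS localization formula, see Cycon et al.\ (1987).

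\begin{lemma}\label{mix}
Almost everywhere on $\Y$,
\[
U(\wh\eta)\le\sum_kw_kU(\eta^k)+4\gamma^2\sum_k(w_k+2^{-\gamma})|\nabla\phi_k|^2 .
\]
\end{lemma}
\begin{proof}
The scores are locally Lipschitz, $\gamma>2$, and $\Phi=\sum_k\phi_k^\gamma\ge1$ by Proposition \ref{sep}. Put $\delta^k=\eta^k-\wh\eta$. Since $\sum_kw_k\delta^k=0$ and $\sum_k\nabla w_k=0$, we have
\begin{align*}
|y-\wh\eta|^2&=\sum_kw_k|y-\eta^k|^2-\sum_kw_k|\delta^k|^2,\\
\dv\wh\eta-\sum_kw_k\dv\eta^k&=\sum_k\nabla w_k\cdot\delta^k
=\frac{\gamma}{\Phi}\sum_k\phi_k^{\gamma-1}\nabla\phi_k\cdot\delta^k .
\end{align*}
Consequently,
\[
U(\wh\eta)-\sum_kw_kU(\eta^k)
=\frac1\Phi\sum_k\Big\{2\gamma\phi_k^{\gamma-1}\nabla\phi_k\cdot\delta^k-\phi_k^\gamma|\delta^k|^2\Big\}
\le\frac{\gamma^2}{\Phi}\sum_k\phi_k^{\gamma-2}|\nabla\phi_k|^2 .
\]
Finally, $\phi_k^{\gamma-2}\le4(\phi_k^\gamma+2^{-\gamma})$, as one sees by distinguishing $\phi_k\ge1/2$ from $\phi_k<1/2$.
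\end{proof}

We can now prove our main result.

\begin{thm}\label{oracle}
For almost every $y\in\Y$,
\begin{equation}\label{pointwise}
U(\wh\eta)\le\min_{0\le k\le\ell}\{C_k+R_k\}+3\kappa .
\end{equation}
For all $m,n,p$, every design $X$ of rank $q\ge1$ and every $A$,
\begin{equation}\label{risk}
\EE\|X\wh A-XA\|_F^2\le\min_{0\le k\le\ell}\Big\{\sum_{j>k}d_j^2(XA)+\sigma^2k(n+q-k)+\sigma^2(R_k+3\kappa)\Big\}.
\end{equation}
In particular, (\ref{main}) holds with a numerical constant $c$.
\end{thm}
\begin{proof}
We begin with the gradients of the scores. Let $0<k<\ell$ and write $W_k=2\sum h^{-2}$, where $h$ runs over the linear forms $y_j\pm y_i$ with $j\le k<i$. Each form is positive on $\Y$ and has a gradient of length $\sqrt2$. Hence
\[
|\nabla W_k|\le4\sqrt2\sum h^{-3}\le4\sqrt2\,(W_k/2)^{3/2}=2W_k^{3/2}.
\]
It follows that $|\nabla W_k^{-1/2}|\le1$ and $|\nabla f_k|^2\le4R_k/\Lambda$.

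Almost everywhere, $\nabla H_*=\nabla H_l$ for an index $l$ with $H_l=H_*$. Where $g_k>0$ we have $0\le H_k-H_l<\kappa$. Since the penalties $2D_j+R_j$ lie in $[0,\ell\mu_*]$, we get there
\[
\kappa^2|\nabla g_k|^2=|\nabla(T_k-T_l)|^2=4|T_k-T_l|\le4(\kappa+\ell\mu_*)\le4N\mu_* .
\]
By (\ref{tune}), this gives $|\nabla g_k|^2\le\kappa/\Lambda$. Almost everywhere, $\nabla\phi_k$ vanishes on $\{\phi_k=0\}$ and equals $\nabla f_k$ or $\nabla g_k$ on $\{\phi_k>0\}$. Therefore, for $0\le k\le\ell$,
\begin{equation}\label{grad}
4\gamma^2|\nabla\phi_k|^2\le16\gamma^2R_k/\Lambda+\kappa .
\end{equation}

Next, $w_k>0$ implies $f_k>0$ and $g_k>0$, and so
\begin{equation}\label{supp}
W_k\le4R_k/\Lambda,\qquad H_k\le H_*+\kappa .
\end{equation}
For such $k$, Proposition \ref{eachk}, (\ref{grad}) and the choice $\Lambda=4+16\gamma^2$ give
\[
U(\eta^k)+4\gamma^2|\nabla\phi_k|^2\le C_k+R_k+\kappa\le H_*+2\kappa .
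\]
Moreover, by (\ref{grad}), (\ref{Rk}) and $2^\gamma=(N+1)^2$,
\[
2^{-\gamma}\sum_k4\gamma^2|\nabla\phi_k|^2\le2^{-\gamma}\sum_k(R_k+\kappa)\le\frac{(\ell+1)(2\ell+1)}{(N+1)^2}\,\kappa\le\kappa .
\]
Inserting the last two displays in Lemma \ref{mix} proves (\ref{pointwise}).

It remains to check that $\wh\eta$ is regular. The weights have bounded gradients, by (\ref{grad}) and $\Phi\ge1$. On $\{w_k=0\}$, the term $w_k\eta^k$ and its gradient vanish almost everywhere. On $\{w_k>0\}$, all the quantities $1/(y_j\pm y_i)$ with $j\le k<i$ are bounded, by (\ref{supp}). The sums in (\ref{etak}) are linear combinations of these quantities, so they and their derivatives are bounded there. This gives the two growth conditions. If $a=0$, then $\eta^\ell_\ell=y_\ell$ and $0\le\eta^k_\ell\le y_\ell W_k/2$ for $k<\ell$, which gives the last condition.

We may thus take expectations in (\ref{pointwise}). Lemmas \ref{stein} and \ref{mallows} yield (\ref{risk}), and (\ref{main}) follows from (\ref{Rk}).
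\end{proof}

For $1\le r\le\ell$, denote the minimax risk over all estimators $\bar A$ by
\[
\M_r=\inf_{\bar A}\ \sup_{r(A)\le r}\EE\|X\bar A-XA\|_F^2 .
\]

\begin{cor}\label{minimax}
For every design $X$ and every $1\le r\le\ell$,
\[
\sigma^2D_r\le\M_r\le\sup_{r(A)\le r}\EE\|X\wh A-XA\|_F^2
\le\sigma^2D_r\Big(1+4c\min\Big\{\frac{\log^{2/3}N}{N^{1/3}},\ \frac{\log^3N}{r}\Big\}\Big).
\]
\end{cor}
\begin{proof}
The lower bound is Lemma \ref{lower} in Appendix B. For the upper bound, take $k=r$ in (\ref{main}) and use $D_r\ge rN/2$.
\end{proof}

\noindent{\sc Remarks.}
(i) The estimator does not depend on $r$. It is therefore adaptive minimax, with the exact constant, as soon as $n+q\to\infty$. Nothing is required of $n/q$, of $r$, or of the singular values of $X$ and $A$.

(ii) Some remainder is unavoidable in (\ref{main}), since an estimator of $XA$ with zero risk at $A=0$ vanishes almost surely. We do not claim that the order of $\Delta_k$ is the best possible. If $\ell$ stays bounded, for instance, the remainder in Matsuda (2022) is smaller.

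(iii) Theorem \ref{oracle} sharpens the bound in expectation of Bunea, She and Wegkamp (2011) for Gaussian errors. It does not address their results for subGaussian errors or for rank estimation. Indeed, the coordinates $i>k$ in (\ref{etak}) do not vanish for $k\ge1$, and $\wh A$ is in general not of low rank.

\subsection{Explicit constants and unknown variance}

The constant $c$ produced by the proof above is large. We now give an estimator with a remainder of order $\ell$, which is negligible only for growing rank, but with small constants.

If the term $\dv\eta$ is ignored, (\ref{U}) is minimized by $\eta=y-\xi(y)$. This rule is singular at ties. We regularize it by a proximal step in the sense of Moreau (1965). For $0<t\le1/2$ and $s>0$, let $x=x(y)$ minimize
\begin{equation}\label{prox}
\tfrac12|x-(1-t)y|^2-ts\log J(x)
\end{equation}
over $\Y$, and set $\wt\eta=(y-x)/t$ and $\wt A=A(\wt\eta)$. When $\sigma^2$ is known, we take $s=1$. When it is unknown and $\nu=n(m-q)\ge3$, we take
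\[
s=\wh\sigma^2/\sigma^2,\qquad \wh\sigma^2=\|Y-PY\|_F^2/(\nu-2).
\]
As $J$ is homogeneous, this amounts to using $\wh\sigma$ instead of $\sigma$ in the procedure with $s=1$. Thus $\wt A$ does not involve $\sigma$.

\begin{thm}\label{second}
Let $0<t\le1/2$. If $\sigma^2$ is known, then
\[
\EE\|X\wt A-XA\|_F^2\le\min_{0\le k\le\ell}\Big\{\sum_{j>k}d_j^2(XA)+\frac{1+t}{1-t}\,\sigma^2D_k\Big\}+\frac{2\sigma^2\ell}{t}.
\]
If $\sigma^2$ is estimated as above, the same bound holds with the additional term $10\sigma^2nq/\{t(\nu-2)\}$.
\end{thm}
\begin{proof}
The function $\log J$ is a sum of logarithms of linear forms that are positive on $\Y$. Hence it is concave, and $y\cdot\xi(x)\ge0$ for all $x,y\in\Y$. The function (\ref{prox}) is strictly convex and tends to infinity when $|x|\to\infty$ or $J(x)\to0$. The only other boundary points have $a=0$ and $x_\ell=0$, and there its derivative in $x_\ell$ equals $-(1-t)y_\ell<0$. The minimizer therefore exists in $\Y$. With $z=s\xi(x)$, it satisfies
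\begin{equation}\label{foc}
x=(1-t)y+tz,\qquad \wt\eta=y-z=\frac{x-z}{1-t}.
\end{equation}
By the implicit function theorem, $x(y)$ has Jacobian $(1-t)\{I-ts\nabla^2\log J(x)\}^{-1}$, which is symmetric with eigenvalues in $(0,1)$. Thus $\wt\eta$ is Lipschitz and $\dv\wt\eta\le\ell/t$. If $a=0$, then $z_\ell\le0$, so $0<x_\ell\le y_\ell$ and $|\wt\eta_\ell|\le y_\ell/t$. Hence $\wt\eta$ is regular for each fixed $s$.

By concavity, $(y-x)\cdot\{\xi(y)-\xi(x)\}\le0$. Together with (\ref{foc}), this gives
\[
\wt\eta\cdot\xi(y)\le\wt\eta\cdot\xi(x)=\frac{e_0-|z|^2/s}{1-t}.
\]
Substituting in (\ref{U}), we obtain
\begin{equation}\label{Uprox}
U(\wt\eta)\le\frac{2e_0}{1-t}-nq+\frac{2\ell}{t}-\rho F,
\qquad F=\frac{1+t}{1-t}|z|^2,\qquad \rho=\frac{2/s-1+t}{1+t}.
\end{equation}
Let $k$ attain the minimum in the statement. By Lemma \ref{calogero} and the convexity of $T_k$,
\[
|z|^2\ge s^2|\xi^-(x)|^2\ge2se_k-T_k(x)\ge2se_k-(1-t)T_k(y)-t|z|^2 .
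\]
In other words,
\[
F\ge F_0:=\frac{2se_k}{1-t}-T_k(y).
\]
If $s=1$, then $\rho=1$, and (\ref{Uprox}) and (\ref{ek}) give $U(\wt\eta)\le C_k+2tD_k/(1-t)+2\ell/t$. Lemmas \ref{stein} and \ref{mallows} prove the first claim.

For the second claim, $s$ is independent of $Z$ and $(\nu-2)s$ has the $\chi^2_\nu$ distribution. We apply Lemma \ref{stein} conditionally on $s$. We have
\[
\EE\,s^{-1}=1,\qquad \EE\,s=1+\frac2{\nu-2},\qquad \EE(s-1)^2=\frac{2\nu+4}{(\nu-2)^2}\le\frac{10}{\nu-2}.
\]
Hence $\EE\rho=1$ and $\EE[\rho s]\ge1-2(1-t)/(\nu-2)$, so that
\begin{equation}\label{F0}
\EE[-\rho F_0]\le\EE\,T_k-\frac{2e_k}{1-t}+\frac{4nq}{\nu-2}.
\end{equation}
It remains to bound $-\rho(F-F_0)$. By (\ref{foc}) and $y\cdot z\ge0$, we have $t|z|^2\le x\cdot z=se_0\le snq$. Also $0\le F-F_0\le F+T_k$ and $-\rho\le(s-2)_+/\{s(1+t)\}$. Therefore
\[
-\rho(F-F_0)\le(s-2)_+\Big(\frac{2nq}{t}+\frac{T_k}{2}\Big).
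\]
Comparing the minimizer $k$ with the index $\ell$ shows that $\sum_{j>k}d_j^2(\Theta)\le3nq$, so $\EE\,T_k\le4nq$ by Lemma \ref{mallows}. Since $(s-2)_+\le(s-1)^2/4$, the last display has expectation at most $7.5\,nq/\{t(\nu-2)\}$. We add this to (\ref{F0}), insert the sum in (\ref{Uprox}) and conclude as before.
\end{proof}

\noindent{\sc Remarks.}
(i) For known variance and $t=1/2$, the stochastic term is $\sigma^2(3D_k+4\ell)\le5\sigma^2k(n+q)$ for $k\ge1$. This is smaller than the corresponding term of (\ref{bsw}) in every dimension.

(ii) The choice $t/(1-t)=(\ell/D_r)^{1/2}$ gives the explicit bounds
\[
D_r\le\M_r/\sigma^2\le D_r+4\sqrt{\ell D_r}+2\ell .
\]

(iii) We have $nq/(\nu-2)\le3q$. For $r(A)\le r$, $r\ge4$ and $t=r^{-1/2}$, the risk with estimated variance is thus at most $\{1+O(r^{-1/2})\}\sigma^2D_r$. For $n\ge3$ this holds even if $m=q+1$.

\section{Comparison with nuclear norm penalization}

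Let $X=I$. The estimator that minimizes $\|Y-B\|_F^2+2\tau\sum_jd_j(B)$ then applies a soft threshold to the singular values of $Y$. Donoho and Gavish (2014) studied it in the regime
\[
N\to\infty,\qquad \frac{n\wedge q}{n\vee q}\to\beta\in(0,1],\qquad \frac{r}{n\wedge q}\to\varrho\in(0,1).
\]
They computed the limit $\M^{\rm nuc}(\varrho,\beta)$ of its maximal risk over matrices of rank at most $r$, divided by $\sigma^2nq$, for the best choice of $\tau$. They showed that
\begin{equation}\label{dg}
\M^{\rm nuc}(\varrho,\beta)=2(1+\sqrt\beta+\beta)\varrho+o(\varrho)\qquad\text{as }\varrho\to0 .
\end{equation}
For the corresponding limit $\M^*(\varrho,\beta)$ of $\M_r/(\sigma^2nq)$ they proved the lower bound $\varrho+\beta\varrho-\beta\varrho^2$. They conjectured that $\M^{\rm nuc}(\varrho,1)/\M^*(\varrho,1)\to3$ as $\varrho\to0$.

\begin{cor}
The limit $\M^*(\varrho,\beta)$ exists and equals $\varrho+\beta\varrho-\beta\varrho^2$. It is attained by $\wh A$ for all $\varrho$ and $\beta$. Consequently,
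\[
\lim_{\varrho\to0}\frac{\M^{\rm nuc}(\varrho,\beta)}{\M^*(\varrho,\beta)}=2\Big(1+\frac{\sqrt\beta}{1+\beta}\Big),
\]
which equals $3$ for $\beta=1$.
\end{cor}
\begin{proof}
We have $D_r/(nq)\to\varrho+\beta\varrho-\beta\varrho^2$. Apply Corollary \ref{minimax} and (\ref{dg}).
\end{proof}

The factor three was previously found for a fixed rank by Gavish and Donoho (2014), and the value of $\M^*$ agrees with the Bayesian limit of He et al.\ (2026). In both works the spectrum of the signal is fixed before the dimensions grow. Here the supremum over the signal is taken first.

\appendix

\section{Proof of Lemma \ref{stein}}

Give each pair $(u_j,v_j)$ an independent random sign, which does not change $A(\eta)$. We use the Jacobian of the singular value decomposition, see, for instance, Edelman and Rao (2005): Lebesgue measure on $q\times n$ matrices corresponds to a constant multiple of $J(y)\,dy$ times the invariant measures on the orthonormal frames $(u_j)$ and $(v_j)$. Put $b_j=u_j'\Theta v_j$, so that $|b|\le\|\Theta\|_F$. The joint density of $y$ and the frames is then proportional to
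\[
\psi(y)=J(y)\exp(-|y|^2/2+b\cdot y),\qquad\text{and}\qquad \nabla\psi=(\xi-y+b)\psi .
\]
Both $J$ and $\xi J=\nabla J$ are polynomials. If $\alpha>0$, then $a\ge2$, so $y_\ell^2$ divides $J$ and $y_\ell$ divides $\nabla J$. For regular $\eta$, the quantities $|\eta|^2$, $\eta_i\xi_i$ and $\partial_i\eta_i$ are therefore integrable.

Fix the frames and all coordinates but $y_i$, and integrate $\partial_i(\eta_i\psi)$ over $(y_{i+1},y_{i-1})$, where $y_0=\infty$ and $y_{\ell+1}=0$. The product $\eta_i\psi$ tends to zero at infinity, and also at ties, where $J$ vanishes. As $y_\ell\to0$, the product $\eta_\ell J$ is $O(y_\ell^{a-1})$ if $a\ge2$ and $O(y_\ell)$ if $a\in\{0,1\}$. There are thus no boundary terms, and summing over $i$ gives
\[
\EE[\eta\cdot b]=\EE[\eta\cdot y-\eta\cdot\xi-\dv\eta].
\]
The loss divided by $\sigma^2$ equals $|\eta|^2-2\eta\cdot b+\|\Theta\|_F^2$, and $\|\Theta\|_F^2=\EE|y|^2-nq$. The lemma follows. \qed

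\section{The minimax lower bound}

Donoho and Gavish (2014) give the bound $\sigma^2(D_r-r)$ for $X=I$. The usual tangent space argument gives the following form.

\begin{lemma}\label{lower}
For every $X$ and $1\le r\le\ell$, we have $\M_r\ge\sigma^2D_r$.
\end{lemma}
\begin{proof}
The statistic $Z$ is sufficient, and every $\Theta$ of rank at most $r$ arises from the matrix $A=\sigma X^-\Gamma\Theta$, whose rank is at most $r$. It is therefore enough to consider estimation of $\Theta$ from $Z$.

Let $\T$ be the space of $q\times n$ matrices $G$ whose lower right $(q-r)\times(n-r)$ block vanishes. Its dimension is $D_r$. Let $\T_L$ be its Frobenius ball of radius $L$, and let $\Theta_0$ have upper left block $I_r$ and zeros elsewhere. For $\lambda>L$ and $G\in\T_L$, the matrix
\[
\Theta_{\lambda,G}=\begin{pmatrix}\lambda I_r+G_{11}&G_{12}\\ G_{21}&G_{21}(\lambda I_r+G_{11})^{-1}G_{12}\end{pmatrix}
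\]
has rank $r$. As $\lambda\to\infty$, we have $\Theta_{\lambda,G}-\lambda\Theta_0-G\to0$ uniformly on $\T_L$. Hence the total variation distance between the laws of $Z$ with means $\Theta_{\lambda,G}$ and $\lambda\Theta_0+G$ also tends to zero uniformly.

Given an estimator $\bar\Theta$, let $\bar G$ be the projection of $\bar\Theta-\lambda\Theta_0$ onto $\T_L$. The projection of $\Theta_{\lambda,G}-\lambda\Theta_0$ is $G$, so
\[
\|\bar G-G\|_F^2\le\min\{\|\bar\Theta-\Theta_{\lambda,G}\|_F^2,\ 4L^2\}.
\]
Letting $\lambda\to\infty$, we find that $\M_r/\sigma^2$ is at least the minimax risk for the mean of a $D_r$-dimensional normal vector with identity covariance, when the mean lies in a ball of radius $L$. This risk tends to $D_r$ as $L\to\infty$. To see this, use a product prior on the inscribed cube and the fact that the minimax risk for a $N(\theta,1)$ mean with $|\theta|\le L$ tends to one, see Bickel (1981).
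\end{proof}

\begin{thebibliography}{99}\small

\bibitem{An} Anderson, T.W. (1951). Estimating linear restrictions on regression coefficients for multivariate normal distributions. \emph{Ann. Math. Statist.} 22.

\bibitem{Bi} Bickel, P.J. (1981). Minimax estimation of the mean of a normal distribution when the parameter space is restricted. \emph{Ann. Statist.} 9.

\bibitem{BW} Bing, X. and Wegkamp, M.H. (2019). Adaptive estimation of the rank of the coefficient matrix in high-dimensional multivariate response regression models. \emph{Ann. Statist.} 47. arXiv:1704.02381.

\bibitem{BSW} Bunea, F., She, Y. and Wegkamp, M.H. (2011). Optimal selection of reduced rank estimators of high-dimensional matrices. \emph{Ann. Statist.} 39. arXiv:1004.2995.

\bibitem{Ca} Calogero, F. (1971). Solution of the one-dimensional $N$-body problems with quadratic and/or inversely quadratic pair potentials. \emph{J. Math. Phys.} 12.

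\bibitem{CST} Cand\`es, E.J., Sing-Long, C.A. and Trzasko, J.D. (2013). Unbiased risk estimates for singular value thresholding and spectral estimators. \emph{IEEE Trans. Signal Process.} 61.

\bibitem{CFKS} Cycon, H.L., Froese, R.G., Kirsch, W. and Simon, B. (1987). \emph{Schr\"odinger Operators}. Springer.

\bibitem{Da} Dalalyan, A.S. (2020). Exponential weights in multivariate regression and a low-rankness favoring prior. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 56. arXiv:1806.09405.

\bibitem{DG} Donoho, D. and Gavish, M. (2014). Minimax risk of matrix denoising by singular value thresholding. \emph{Ann. Statist.} 42. arXiv:1304.2085.

\bibitem{ER} Edelman, A. and Rao, N.R. (2005). Random matrix theory. \emph{Acta Numer.} 14.

\bibitem{EM} Efron, B. and Morris, C. (1972). Empirical Bayes on vector observations: an extension of Stein's method. \emph{Biometrika} 59.

\bibitem{GD1} Gavish, M. and Donoho, D. (2014). The optimal hard threshold for singular values is $4/\sqrt3$. \emph{IEEE Trans. Inform. Theory} 60.

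\bibitem{GD2} Gavish, M. and Donoho, D. (2017). Optimal shrinkage of singular values. \emph{IEEE Trans. Inform. Theory} 63.

\bibitem{Gi} Giraud, C. (2011). Low rank multivariate regression. \emph{Electron. J. Stat.} 5. arXiv:1009.5165.

\bibitem{He} He, Z., Chen, Q., Ma, J., Zhang, H. and Yuan, X. (2026). Extensive-rank matrix denoising under i.i.d.\ non-Gaussian noise. arXiv:2611.29179.

\bibitem{Iz} Izenman, A.J. (1975). Reduced-rank regression for the multivariate linear model. \emph{J. Multivariate Anal.} 5.

\bibitem{Kl} Klopp, O. (2011). Rank penalized estimators for high-dimensional matrices. \emph{Electron. J. Stat.} 5. arXiv:1104.1244.

\bibitem{KLT} Koltchinskii, V., Lounici, K. and Tsybakov, A.B. (2011). Nuclear-norm penalization and optimal rates for noisy low-rank matrix completion. \emph{Ann. Statist.} 39.

\bibitem{Mal} Mallows, C.L. (1973). Some comments on $C_p$. \emph{Technometrics} 15.

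\bibitem{Mat} Matsuda, T. (2022). Adapting to general quadratic loss via singular value shrinkage. arXiv:2205.13840.

\bibitem{Mo} Moreau, J.-J. (1965). Proximit\'e et dualit\'e dans un espace hilbertien. \emph{Bull. Soc. Math. France} 93.

\bibitem{OP} Olshanetsky, M.A. and Perelomov, A.M. (1983). Quantum integrable systems related to Lie algebras. \emph{Phys. Rep.} 94.

\bibitem{Sc} Schott, J.R. (1984). Optimal bounds for the distributions of some test criteria for tests of dimensionality. \emph{Biometrika} 71.

\bibitem{SN} Shabalin, A.A. and Nobel, A.B. (2013). Reconstruction of a low-rank matrix in the presence of Gaussian noise. \emph{J. Multivariate Anal.} 118.

\bibitem{St} Stein, C. (1974). Estimation of the mean of a multivariate normal distribution. \emph{Proc. Prague Symposium on Asymptotic Statistics}.

\bibitem{Tr} Troiani, E., Erba, V., Krzakala, F., Maillard, A. and Zdeborov\'a, L. (2022). Optimal denoising of rotationally invariant rectangular matrices. \emph{Proc. Mathematical and Scientific Machine Learning}.

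\end{thebibliography}

\end{document}
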